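# Nonlinear stability of traveling Maxwellians for the Landau equation with Coulomb and very soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-mass traveling Maxwellian is nonlinearly stable for the inhomogeneous Landau equation on $\mathbb R^3$ with $-3\le\gamma\le-2$, including the Coulomb case. The mass is arbitrary, and no analyticity or symmetry is assumed. Perturbed solutions scatter to a profile that is Gaussian in $x-tv$ for each $v$, but need not be a traveling Maxwellian. We find the sharp rate of convergence in $L^1$. In the Coulomb case it is $t^{-1}\sqrt{\log t}$.

## 1. Introduction

The Landau equation for $F(t,x,v)\ge0$, with $x,v\in\mathbb R^3$, is
$$
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad Q(G,F)=\nabla_v\cdot\int \mathbf a(v-v_*)\,[G_*\nabla F-F\nabla G_*]\,dv_*. \tag{1.1}
$$
Here $\mathbf a(z)=|z|^{\gamma+2}(I-z\otimes z/|z|^2)$, and a star denotes evaluation at $v_*$. The physical case is the Coulomb case $\gamma=-3$.

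A *traveling Maxwellian* is a positive function of finite mass for which both sides of (1.1) vanish. It describes a cloud of gas expanding into vacuum. By Levermore's classification [8] (see also [1, 7]), translations, a Galilean boost and the scalings of (1.1) reduce every traveling Maxwellian to
$$
\mathcal M=m_0(2\pi)^{-3/2}\exp\Big(-\tfrac12|v|^2-\tfrac12|x-tv|^2+v\cdot Bx\Big), \tag{1.2}
$$
where $m_0>0$, $B$ is skew-symmetric, and $S:=I+B^2$ is positive definite.

The collision frequency in the cloud is of order $t^{-3-\gamma}$. For $\gamma>-2$ it is integrable in time, and collisions are a perturbation of free transport. For $\gamma\le-2$ it is not integrable, however small the mass.

### Previous results

* Bardos, Gamba, Golse and Levermore [1] proved stability and scattering near traveling Maxwellians of small mass for the cutoff Boltzmann equation with integrable collision frequency. He and Li [7] treated arbitrary mass for the non-cutoff Boltzmann equation with $-2<\gamma<0$. Their theorems exclude $\gamma\le-2$, which they call the strong collision regime.
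* For the Landau equation, stability of vacuum is due to Luk [12] for $-2<\gamma<0$ and to Chaturvedi [3] for hard potentials.
* Chaturvedi and Luk [4] (August 2026) proved **linear** stability of (1.2) for $\gamma=-3$ and $B=0$. They showed that the macroscopic part does not decay in general, and left open the question of nonlinear stability or instability.
* X. Li [9] (November 2026) proved global existence, thermalization along rays and sharp scattering rates for $-3\le\gamma\le-2$, for a class of data near vacuum. These data may be far from local equilibrium, but they are small, analytic in $v$, and decay only polynomially in $v$. The class contains no traveling Maxwellian.

### The result

We settle the nonlinear question left open in [4]. Let $C_b^\infty$ denote the functions whose derivatives of every order $k\ge0$ are bounded. Call a function of $(t,x,v)$ *regular* if it and all its $(x,v)$-derivatives are continuous, and bounded on compact time intervals. Put
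$$
\Theta(t)=t^{|\gamma|-2}\quad(\gamma<-2),\qquad \Theta(t)=\log t\quad(\gamma=-2).
$$

**Theorem.** Let $-3\le\gamma\le-2$, let $\mathcal M$ be any traveling Maxwellian, and let $t_0\in\mathbb R$. There are $\delta_0,C>0$ with the following property. Suppose that
$$
F(t_0)=\mathcal M(t_0)h_0,\qquad h_0\in C_b^\infty(\mathbb R^6),\qquad \delta:=\|h_0-1\|_{C^{10}}\le\delta_0 .
$$

1. **Stability.** Equation (1.1) has a unique solution $F\ge0$ on $[t_0,\infty)$ with $F/\mathcal M$ regular. It satisfies $|F-\mathcal M|\le C\delta\,\mathcal M^{1/2}$ everywhere.

2. **Asymptotics.** There is a profile of the form
$$
F_\infty(x,v)=n(v)\exp\Big(-\frac{|x-b(v)|^2}{2T(v)}\Big),\qquad n,T>0,
$$
such that, for all large $t$,
$$
\|F(t,x+tv,v)-F_\infty(x,v)\|_{L^1_{x,v}}\le C\delta\,\frac{\sqrt{\log\Theta(t)}}{\Theta(t)}. \tag{1.3}
$$

3. **Sharpness.** There are data with arbitrarily small $\delta>0$ for which the reverse of (1.3) holds for large $t$, with another positive constant. For the same data, $\|F(t)-\mathcal M'(t)\|_{L^1}\not\to0$ for every traveling Maxwellian $\mathcal M'$.

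### Method and credits

The strategy comes from the work of Liu and Yuan [11] on expanding Navier–Stokes flows without bulk viscosity. There a pure dilation is invisible to the dissipation, and in the frame of the expansion the undamped terms acquire time-integrable coefficients. One proves decay of the dissipated quantity, and lets the entropy converge to a "relabeled" profile. The region near vacuum is treated by separate pointwise estimates. In our setting the non-Maxwellian part of $F$ replaces their shear, and the five local fluid parameters replace their entropy.

The kinetic problem has a further obstruction. The natural energy has the inverse local Maxwellian as its weight, and transporting this weight loses a factor $|v|^3$. This loss is classical [2], and it is one of the reasons given in [9] for working with analytic data. We overcome it with the weight (5.8), which contains a truncated cubic correction proportional to the rescaled time $\ell$ that remains. The correction spoils the symmetry of the collision operator. However, the resulting error is $\ell^2$ times the rescaled collision rate, and the expansion keeps this product bounded precisely when $\gamma\ge-3$.

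We also use a variant of the change of variables in [7], the decomposition around the local Maxwellian from [10], time-decreasing Gaussian weights [5, 12], and Oleinik's derivative estimates [13]. Uniformly local energies also appear in [9]. The only estimate quoted from kinetic theory is Guo's coercivity inequality (4.1).

## 2. The expanding frame

It suffices to treat (1.2) with arbitrary $t_0$. Constants may depend on $\gamma,m_0,B,t_0$. Write $\langle z\rangle=(1+|z|^2)^{1/2}$ and set
$$
\tau=\arctan t,\qquad y=e^{-\tau B}\frac{x}{\langle t\rangle},\qquad \xi=e^{-\tau B}\Big(\langle t\rangle v-\frac{(t+B)x}{\langle t\rangle}\Big),\qquad G(\tau,y,\xi)=F(t,x,v).
$$
The map $(x,v)\mapsto(y,\xi)$ is linear and preserves volume. Free trajectories become solutions of
$$
dy/d\tau=\xi,\qquad d\xi/d\tau=-Sy-2B\xi .
$$
Let $\Phi_s$ be this linear flow. It preserves volume and $y\cdot Sy+|\xi|^2$. The dilation in velocity multiplies $Q$ by $\langle t\rangle^{-3-\gamma}$, and $dt=\langle t\rangle^2d\tau$.

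Put $\ell=\pi/2-\tau$ and $O=e^{-\pi B/2}$. Along the trajectory $(x+tv,v)$, the point $(y,\xi)$ tends to $(Ov,-O(x+Bv))$ as $t\to\infty$. Hence
$$
F(t,x+tv,v)=G\big(\tau,\Phi_{-\ell}(Ov,-O(x+Bv))\big). \tag{2.1}
$$

**From now on we write $(x,v)$ for $(y,\xi)$.** On $[\tau_0,\pi/2)$, where $\tau_0=\arctan t_0$, the equation is
$$
DG=\kappa\,Q(G,G),\qquad D=\partial_\tau+v\cdot\nabla_x-(Sx+2Bv)\cdot\nabla_v,\qquad \kappa=(\cos\tau)^{1+\gamma}. \tag{2.2}
$$
The background becomes the steady state
$$
M=\rho\mu,\qquad \rho(x)=m_0e^{-x\cdot Sx/2},\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}.
$$
Put $r=\langle x\rangle$ and $\nu=\kappa\rho$. Since $\gamma\ge-3$,
$$
\kappa\lesssim\ell^{-2},\qquad \nu\ell^2\lesssim1,\qquad \int_{\tau_0}^\tau(1+\kappa)\lesssim \ell^{-1}. \tag{2.3}
$$

Write $G=Mh$ and $f=\sqrt\mu\,(h-1)$. We still denote the initial value of $h$ by $h_0$, so that $\|h_0-1\|_{C^{10}}\simeq\delta$. Define
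$$
\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad Lg=-\Gamma(\sqrt\mu,g)-\Gamma(g,\sqrt\mu).
$$
Then
$$
Df-\tfrac12(v\cdot Sx)f=\nu\mathcal Q,\qquad \mathcal Q:=-Lf+\Gamma(f,f). \tag{2.4}
$$

## 3. Local existence and the dilute region

**Lemma 3.1.** Let $\mathcal A,\mathcal B,\mathcal C,\mathcal S$ be regular, with $\mathcal A$ a nonnegative symmetric matrix. For data in $C_b^\infty$, the equation
$$
Du=\mathcal A:\nabla_v^2u+\mathcal B\cdot\nabla_vu+\mathcal Cu+\mathcal S
$$
has a unique regular solution. With $\Lambda_k=\|(\mathcal A,\mathcal B,\mathcal C)\|_{C^k}$ and $k\ge2$,
$$
\|u(\tau)\|_{C^k}\lesssim_k\|u(\tau_0)\|_{C^k}+\int_{\tau_0}^\tau\Big[(1+\Lambda_2)\|u\|_{C^k}+\Lambda_k\|u\|_{C^2}+\|\mathcal S\|_{C^k}\Big]. \tag{3.1}
$$

*Proof.* A nonnegative function $p$ satisfies $|\nabla p|^2\lesssim\|p\|_{C^2}\,p$. Apply this to $p=e\cdot\mathcal Ae$, where $e$ runs over an orthonormal eigenbasis of a symmetric matrix $Y$. For every first derivative $\partial$ we get Oleinik's inequality
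$$
|\partial\mathcal A:Y|^2\lesssim\Lambda_2\operatorname{tr}(Y\mathcal AY).
$$

Let $\omega=\sum_{|b|\le k}|\partial^bu|^2$. The expression $(D-\mathcal A:\nabla_v^2-\mathcal B\cdot\nabla_v)\omega$ contains the good term
$$
-2\sum_{|b|\le k}\mathcal A\nabla_v\partial^bu\cdot\nabla_v\partial^bu .
$$
By Oleinik's inequality, this absorbs the terms with exactly one derivative on $\mathcal A$, at the cost $C\Lambda_2\omega$. The commutators $[\partial^b,D]$ have constant coefficients and order $|b|$. For terms with $2\le j\le k$ derivatives on a coefficient, interpolation gives
$$
\Lambda_j\|u\|_{C^{k+2-j}}\lesssim\Lambda_2\|u\|_{C^k}+\Lambda_k\|u\|_{C^2}.
$$
So the expression is at most $C\omega^{1/2}$ times the bracket in (3.1). The maximum principle gives (3.1), and also uniqueness.

For existence, add $\epsilon\Delta_{x,v}u$ to the right side. In coordinates moving with $\Phi$, the equation is then uniformly parabolic with regular coefficients. Estimate (3.1) is uniform in $\epsilon$, so we may let $\epsilon\to0$ by compactness. ∎

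For $0<s\le1$ and $A=\mathbf a*_vG$, we have
$$
\mathcal L_s[G]u:=\mu^{-s}Q(G,\mu^su)=A:\nabla_v^2u-2sAv\cdot\nabla_vu+\big(s^2v\cdot Av-s\operatorname{tr}A-\partial_i\partial_jA_{ij}\big)u .
$$
Since $\mathbf a(z)z=0$,
$$
(Av)_i=\mathbf a_{ij}*(v_jG),\qquad v\cdot Av=\mathbf a_{ij}*(v_iv_jG).
$$
The kernel $\mathbf a$ is locally integrable, and it is bounded at infinity because $\gamma\le-2$. The kernel $\partial_i\partial_j\mathbf a_{ij}$ is a multiple of $|z|^\gamma$, or of the Dirac mass if $\gamma=-3$. Therefore
$$
\|\text{coefficients of }\mathcal L_s[G]\|_{C^k}\lesssim_k\max_{|b|\le k}\|\langle v\rangle^6\partial^bG\|_{L^\infty}. \tag{3.2}
$$

**Local existence.** Start from $h^0=1$ and solve $Dh^{n+1}=\kappa\mathcal L_1[Mh^n]h^{n+1}$ with data $h_0\ge0$. The iterates are nonnegative. By (3.1) and (3.2), they are bounded in $C^2$ on an interval whose length depends only on $\|h_0\|_{C^2}$ and a bound for $\kappa$. Since (3.1) is then linear in the higher norms, they are bounded in every $C^k$ on the same interval.

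The maximum principle gives
$$
\|(h^{n+1}-h^n)(\tau)\|_{C^0}\lesssim\int_{\tau_0}^\tau\|h^n-h^{n-1}\|_{C^0}.
$$
So the iterates converge to a regular solution $h\ge0$. The same difference estimate gives uniqueness. The solution continues within $[\tau_0,\pi/2)$ as long as $\|h\|_{C^2}$ stays bounded.

**Lemma 3.2.** Suppose that $\delta\le1$ and
$$
\|M^{3/4}(h-1)\|_{C^2}\le1\quad\text{on }[\tau_0,T]. \tag{H}
$$
There are constants $C,K$, independent of $T$, such that on this interval
$$
\|h-1\|_{C^{10}}\le C\delta e^{C/\ell}, \tag{3.3}
$$
$$
\sum_{|b|\le8}|\partial^b(h-1)|\le C\delta e^{C|v|}\qquad\text{wherever }r^2\ell\ge K. \tag{3.4}
$$

*Proof.* The function $u_s=M^{1-s}(h-1)$ solves
$$
Du_s=\kappa\mathcal L_s[G]u_s+\kappa\mathcal L_s[G-M]M^{1-s}.
$$
By (3.1), (3.2) and (H), for $s\in\{1/4,1\}$ and $2\le k\le10$,
$$
\|u_s(\tau)\|_{C^k}\lesssim\delta+\int_{\tau_0}^\tau(1+\kappa)\Big[\|u_s\|_{C^k}+\|u_{1/4}\|_{C^k}\big(1+\|u_s\|_{C^2}\big)\Big].
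$$
Apply Gronwall's inequality and (2.3) with $(s,k)=(1/4,10)$, then $(1,2)$, then $(1,10)$. This proves (3.3).

Next,
$$
Dh=\nu\big(\mathcal L_1[\mu h](h-1)+\mathcal L_1[\mu(h-1)]1\big).
$$
By (3.2) and (3.3), the derivatives of order at most $8$ of the right side are $O(\delta e^{C_1/\ell-4c_1|x|^2})$, for some $C_1,c_1>0$.

Let $x(\tau')$ be the position component of $\Phi_{\tau'-\tau}(x,v)$, and let $\ell'=\pi/2-\tau'$. For $\tau'\le\tau$,
$$
|x(\tau')-x|\lesssim\ell'(|x|+|v|).
$$
If $|x|\ge1$, it follows that at each $\tau'$ either $|x(\tau')|\ge|x|/2$ or $1/\ell'\lesssim1+|v|$. Integrating along the linear flow, we obtain for $|x|\ge1$
$$
\sum_{|b|\le8}\big|\partial^b(h-h_0\circ\Phi_{\tau_0-\tau})\big|\lesssim\delta e^{C_1/\ell-c_1|x|^2}+\delta e^{C|v|}\int_{\tau_0}^\tau e^{-4c_1|x(\tau')|^2}d\tau'. \tag{3.5}
$$
This gives (3.4) with $K=\max(2\pi,2C_1/c_1)$. ∎

Thus the solution is controlled at $x$ until the remaining time is of order $r^{-2}$. On the remaining interval we can afford an energy inequality with growth rate $r^2$.

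## 4. Collision estimates

Let $(\cdot,\cdot)$ and $\|\cdot\|$ denote the inner product and norm of $L^2_v$. Let $P$ be the orthogonal projection onto
$$
\ker L=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}\sqrt\mu .
$$
For a vector $\xi$ and a function $g(v)$, put
$$
|\xi|_v^2=\langle v\rangle^\gamma\big(|\xi|^2+|v\times\xi|^2\big),\qquad [g]^2=|\nabla g|_v^2+\langle v\rangle^{\gamma+2}g^2 .
$$
Note that $|\xi|_v\le\langle v\rangle^{1+\gamma/2}|\xi|$, that $|v|_v\le\langle v\rangle^{1+\gamma/2}$, and that $[g]\le|g|+|\nabla g|$.

Guo's coercivity estimate [6], valid for $\gamma\ge-3$, states that
$$
(Lg,g)\ge c\int[(I-P)g]^2\,dv. \tag{4.1}
$$

Call a locally Lipschitz function $\Psi(v)$ *$\eta$-admissible* if
$$
|\Psi|\le\eta\langle v\rangle^2,\qquad |\nabla\Psi|_v\le\eta\langle v\rangle^{1+\gamma/2}.
$$
Define
$$
\|g\|_\Psi^2=\int e^\Psi g^2\,dv,\qquad \|g\|_{\Psi,*}^2=\int e^\Psi[g]^2\,dv .
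$$

For a multi-index $\beta$, define $\Gamma_\beta$ by
$$
(\Gamma_\beta(f,g),\psi)=-\iint\mathbf a(v-v_*)(f_*\nabla g-g\nabla f_*)\cdot\big((\partial^\beta\sqrt\mu)_*\nabla\psi-(\nabla\partial^\beta\sqrt\mu)_*\psi\big)\,dv_*dv .
$$
The identity $\mathbf a(z)z=0$ shows that $\Gamma_0=\Gamma$. Translating $v$ and $v_*$ together gives the Leibniz rule
$$
\partial_{v_j}\Gamma_\beta(f,g)=\Gamma_{\beta+e_j}(f,g)+\Gamma_\beta(\partial_jf,g)+\Gamma_\beta(f,\partial_jg). \tag{4.2}
$$

**Lemma 4.1.** There is $\eta\in(0,1/16]$ such that, uniformly over $\eta$-admissible $\Psi$,
$$
|(\Gamma_\beta(f,g),e^\Psi\psi)|\lesssim_\beta\|f\|_{\Psi,*}\|g\|_{\Psi,*}\|\psi\|_{\Psi,*}, \tag{4.3}
$$
$$
(Lg,e^\Psi g)\ge c\|g\|_{\Psi,*}^2-C\|Pg\|^2. \tag{4.4}
$$

*Proof.* We have $\mathbf a(z)\xi\cdot\xi=|z|^\gamma|z\times\xi|^2$. Treating $|v-v_*|\ge1$ and $|v-v_*|<1$ separately gives
$$
\mathbf a(v-v_*)\xi\cdot\xi\lesssim\big(1+|v-v_*|^{-1}\big)\langle v_*\rangle^5|\xi|_v^2 .
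$$
Apply Cauchy–Schwarz first to the nonnegative form $\mathbf a$ and then in $v_*$, using $|z|^{-1}\in L^2_{\rm loc}$. This gives
$$
|(\Gamma_\beta(f,g),\psi)|\lesssim|f|_\flat\int[g][\psi]\,dv,\qquad |f|_\flat:=\big\|\mu^{1/8}(|f|+|\nabla f|)\big\|. \tag{4.5}
$$
Since $|f|_\flat\lesssim\|f\|_{\Psi,*}$ and $[e^\Psi\psi]\lesssim e^\Psi[\psi]$, estimate (4.3) follows.

For (4.4), let $\tilde g=e^{\Psi/2}g$, so that $\|\tilde g\|_{0,*}\simeq\|g\|_{\Psi,*}$. We compare $(Lg,e^\Psi g)$ with $(L\tilde g,\tilde g)$. With $\sigma=\mathbf a*\mu$,
$$
-(\Gamma(\sqrt\mu,g),\psi)=\int\sigma\big(\nabla g+\tfrac v2g\big)\cdot\big(\nabla\psi+\tfrac v2\psi\big).
$$
So this part of $L$ contributes to the difference exactly
$$
-\tfrac14\int(\sigma\nabla\Psi\cdot\nabla\Psi)\,\tilde g^2=O(\eta^2)\|\tilde g\|_{0,*}^2 .
$$
For the other part, (4.5) gives $|(\Gamma(g,\sqrt\mu),\psi)|\lesssim|g|_\flat|\psi|_\flat$. Moreover,
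$$
|(e^{\pm\Psi/2}-1)\tilde g|_\flat+\|P(\tilde g-g)\|\lesssim\eta\|\tilde g\|_{0,*}.
$$
The whole difference is therefore $O(\eta)\|\tilde g\|_{0,*}^2$. Apply (4.1) to $\tilde g$ and take $\eta$ small. ∎

## 5. The energy inequality

We choose small constants in the order $q,\theta,\varepsilon$. Throughout this section $\ell\le q$, and implicit constants do not depend on $\varepsilon$ or on time.

### 5.1. Local norms

For $a=(\alpha,\beta)$, put $Z^a=r^{-|\alpha|}\partial_x^\alpha\partial_v^\beta$. These operators obey the usual Leibniz formula, and $|Z^a\nu|\lesssim\nu$.

Let $\mathbb B_z$ be the ball with center $z$ and radius $1/\langle z\rangle$. Let $\operatorname{av}_z$ denote the average over it. On $\mathbb B_z$ we have $\langle z\rangle/2\le r\le2\langle z\rangle$ and $\nu\simeq\nu(z)$. For any Hilbert norm $Y$ in $v$ that does not depend on $x$, the scaled Sobolev inequality gives
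$$
\sup_{\mathbb B_z}\|Z^au\|_Y^2\lesssim\sum_{|b|\le|a|+2}\operatorname{av}_z\|Z^bu\|_Y^2. \tag{5.1}
$$
If $\varphi>0$ and $|\nabla\varphi|\le12r\varphi$, then $\varphi\simeq\varphi(z)$ on $\mathbb B_z$. Fubini's theorem then gives, for $u\ge0$,
$$
\int\varphi u\,dx\simeq\int\varphi(z)\operatorname{av}_zu\,dz. \tag{5.2}
$$

Let $\mathbf e_0=\sqrt\mu,\mathbf e_1,\dots,\mathbf e_4$ be an orthonormal basis of $\ker L$, and put $U_j=(f,\mathbf e_j)$. Since $P\mathcal Q=0$, testing (2.4) against $\mathbf e_j$ and integrating by parts in $v$ gives
$$
|Z^a\partial_\tau U|\lesssim r\sum_{|b|\le|a|+1}\|\mu^{1/8}Z^bf\|. \tag{5.3}
$$
Define
$$
\Psi_{\rm lo}=(q+\ell)\langle v\rangle^2,\qquad \mathcal N=\sum_{|a|\le8}|Z^aU|^2+\sum_{|a|\le7}\|Z^af\|_{\Psi_{\rm lo}}^2 .
$$
In the rest of this section we assume
$$
\sup_z\operatorname{av}_z\mathcal N\le\varepsilon^2. \tag{H$'$}
$$
By (5.1), $|Z^aU|+\|Z^af\|_{\Psi_{\rm lo}}\lesssim\varepsilon$ at every $x$, for $|a|\le5$.

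### 5.2. The local Maxwellian

Let $M_U(v)$ be the Maxwellian with the same mass, momentum and energy as $\mu+\sqrt\mu\sum_jU_j\mathbf e_j$. Put
$$
m(U)=\frac{M_U-\mu}{\sqrt\mu},\qquad g=f-m(U),\qquad \Psi_U=\log\frac{\mu}{M_U}.
$$
For small $U$, the function $m$ is smooth, $m(0)=0$, and its derivatives in $(U,v)$ are $O(e^{-|v|^2/5})$. The function $\Psi_U$ is a combination of $1,v,|v|^2$ whose coefficients are smooth in $U$ and vanish at $U=0$.

We have $Pg=0$. For $V\in\mathbb R^5$,
$$
Pm'(U)V=\sum_jV_j\mathbf e_j,\qquad e^{\Psi_U}m'(U)V=\sqrt\mu\,(\partial_U\log M_U)V\in\ker L. \tag{5.4}
$$
Since $Q(M_U,M_U)=0$, every term of $\mathcal Q$ contains $g$:
$$
\mathcal Q=-Lg+\Gamma(m,g)+\Gamma(g,m)+\Gamma(g,g). \tag{5.5}
$$

If $\alpha\ne0$, then $Z^am(U)$ is a sum of terms
$$
\partial_v^\beta m^{(k)}(U)\big[Z^{\alpha_1}U,\dots,Z^{\alpha_k}U\big],\qquad |\alpha_i|\ge1,\quad\sum_i\alpha_i=\alpha. \tag{5.6}
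$$
For $|a|\le8$, at most one factor has order greater than $4$. Hence
$$
|Z^am|+|\nabla_vZ^am|\lesssim e^{-|v|^2/5}\sum_{|b|\le|a|}|Z^bU|\qquad(|a|\le8).
$$
In particular,
$$
\|Z^am\|_{\Psi_{\rm lo},*}+\|Z^ag\|_{\Psi_{\rm lo},*}\lesssim\varepsilon\qquad(|a|\le4). \tag{5.7}
$$

### 5.3. The top-order weight

Define
$$
\boxed{\ \Psi_{\rm top}=\min\big\{\Psi_U+r\ell\langle v\rangle^3,\ \Psi_{\rm lo}\big\}.\ } \tag{5.8}
$$
This function is locally Lipschitz. Statements about its derivatives hold almost everywhere.

**Lemma 5.1.** If $q$ is small and $\varepsilon\ll q$, the following hold.

(a) Both $\Psi_{\rm lo}$ and $\Psi_{\rm top}$ are $\eta$-admissible.

(b) We have $0\le\Psi_{\rm top}-\Psi_U\le r\ell\langle v\rangle^3$ and $|\nabla_v(\Psi_{\rm top}-\Psi_U)|\lesssim r\ell\langle v\rangle^2$.

(c) For each $\Lambda>0$, both weights satisfy $D\Psi+\Lambda r\langle v\rangle\le C_\Lambda r^2$.

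*Proof.* We have $|\Psi_U|\le\frac q2\langle v\rangle^2$ and $|\nabla_v\Psi_U|_v\lesssim\varepsilon\langle v\rangle^{1+\gamma/2}$. Therefore:

* where the first entry of (5.8) is the minimum, $r\ell\langle v\rangle\le3q$;
* where the second entry is the minimum, $r\ell\langle v\rangle\ge q/2$.

Since $\nabla_v(r\ell\langle v\rangle^3)=3r\ell\langle v\rangle v$, both weights are $Cq$-admissible. This proves (a).

The first claim in (b) follows from $\Psi_U\le\Psi_{\rm lo}$. The gradient bound is clear in the first region. In the second region, $|\nabla_v(\Psi_{\rm lo}-\Psi_U)|\lesssim q\langle v\rangle\lesssim r\ell\langle v\rangle^2$.

For (c), first note that
$$
D\Psi_{\rm lo}=-\langle v\rangle^2-2(q+\ell)\,v\cdot Sx\le-\langle v\rangle^2+Cr\langle v\rangle .
$$
By (5.3), $|\partial_\tau U|+|\nabla_xU|\lesssim\varepsilon r$, so $|D\Psi_U|\lesssim\varepsilon r\langle v\rangle^3$. In the first region,
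$$
D(r\ell\langle v\rangle^3)=-r\langle v\rangle^3+\ell\,\frac{v\cdot x}{r}\langle v\rangle^3-3r\ell\langle v\rangle\,v\cdot Sx\le-(1-Cq)\,r\langle v\rangle^3 .
$$
Thus $D\Psi_{\rm top}\le-\frac12r\langle v\rangle^3$ there. Young's inequality gives (c) in both regions. ∎

### 5.4. The energy

Set
$$
(f_a,\Psi_a)=\begin{cases}(Z^ag,\ \Psi_{\rm lo}),&|a|\le7,\\ (Z^ag+m'(U)Z^aU,\ \Psi_{\rm top}),&|a|=8.\end{cases}
$$
Note that $Z^aU=0$ if $\beta\ne0$, and that $\Psi_a\le\Psi_b$ if $|b|\le|a|$. Define the following functions of $(\tau,x)$:
$$
E=\sum_{|a|\le7}|Z^aU|^2+\sum_{|a|\le8}\theta^{|a|}\|f_a\|_{\Psi_a}^2,\qquad d_a=\|Z^ag\|_{\Psi_a,*},\qquad \mathcal D=\sum_{|a|\le8}d_a^2 .
$$
If $|a|=8$ and $\beta=0$, then $|Z^aU|=\|Pf_a\|$ by (5.4). Together with the bounds on $Z^am$, this shows that for fixed $\theta$
$$
E\simeq\sum_{|a|\le8}\|Z^af\|_{\Psi_a}^2\gtrsim\mathcal N. \tag{5.9}
$$

**Proposition 5.2.** One can fix $\theta$ and $\varepsilon$ so that (H′) implies
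$$
\frac d{d\tau}\int\varphi E\,dx\le C\int r^2\varphi E\,dx \tag{5.10}
$$
for every $\varphi(x)>0$ with $|\nabla\varphi|\le12r\varphi$ and $r^2\varphi\in L^1$. The constant is independent of $\varphi$ and $\tau$.

*Proof.* All integrals below converge because $h$ is regular.

**Step 1: the equation for $f_a$.** We claim that
$$
Df_a=Z^a(\nu\mathcal Q)+\mathcal R_a,\qquad |\mathcal R_a|\lesssim r\langle v\rangle\sum_{|b|\le|a|}|f_b|+re^{-|v|^2/6}E^{1/2}. \tag{5.11}
$$
Write $f_a=Z^af-n_a$. By (2.4),
$$
\mathcal R_a=[D,Z^a]f+\tfrac12Z^a\big((v\cdot Sx)f\big)-Dn_a .
$$
The first two terms are bounded by $Cr\langle v\rangle\sum_{|b|\le|a|}|Z^bf|$. Also $|Z^bf|\le|f_b|+Ce^{-|v|^2/5}E^{1/2}$.

The function $n_a$ is either $\partial_v^\beta m(U)$ or a sum of terms (5.6) with all $|\alpha_i|\le7$. Indeed, the only term containing eight derivatives of $U$ was included in $f_a$. By (5.3),
$$
|DZ^bU|\lesssim r\langle v\rangle E^{1/2}\quad(|b|\le7),\qquad |DZ^bU|\lesssim\varepsilon r\langle v\rangle\quad(|b|\le4).
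$$
In each term of $Dn_a$, bound the factor of highest order using $E^{1/2}$ and the others using $\varepsilon$. This gives $|Dn_a|\lesssim re^{-|v|^2/6}E^{1/2}$ and proves (5.11).

Since $\operatorname{div}_v(Sx+2Bv)=0$, it follows that
$$
\partial_\tau\|f_a\|_{\Psi_a}^2+\operatorname{div}_x\!\int ve^{\Psi_a}f_a^2\,dv=\int e^{\Psi_a}\big(f_a^2D\Psi_a+2f_a\mathcal R_a\big)dv+2\big(Z^a(\nu\mathcal Q),e^{\Psi_a}f_a\big). \tag{5.12}
$$

**Step 2: the collision term tested against $Z^ag$.** Write $Z^a(\nu\mathcal Q)=-\nu LZ^ag+H_a$. We claim that
$$
|(H_a,e^{\Psi_a}\psi)|\lesssim\nu\Big(\sum_{|b|<|a|}d_b+\Xi\Big)\|\psi\|_{\Psi_a,*},\qquad \Xi:=\varepsilon\mathcal D^{1/2}+\mathcal N^{1/2}\sum_{|b|\le3}d_b. \tag{5.13}
$$
Expand (5.5) by the Leibniz rules, and use (4.3) and $|Z^b\nu|\lesssim\nu$. Each linear term in $H_a$ has fewer than $|a|$ derivatives on $g$.

Each nonlinear term has arguments $Z^bk$ and $Z^{b'}g$, where $k\in\{m,g\}$ and $|b|+|b'|\le|a|$. If $|b|\le4$, then (5.7) bounds the product of their norms by $C\varepsilon d_{b'}$. Otherwise $|b'|\le3$. The product is then at most $C\varepsilon d_b$ if $k=g$, and at most $C\mathcal N^{1/2}d_{b'}$ if $k=m$. This proves (5.13).

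If $\beta=0$, then $PZ^ag=0$. Otherwise, integration by parts gives $\|PZ^ag\|\lesssim d_{(\alpha,0)}$, which is of lower order. So (4.4) and (5.13) give
$$
\big(Z^a(\nu\mathcal Q),e^{\Psi_a}Z^ag\big)\le-c\nu d_a^2+C\nu\sum_{|b|<|a|}d_b^2+C\nu\Xi^2,
$$
with constants independent of $\theta$. Fix $\theta$ so small that, with a new $c>0$,
$$
\sum_{|a|\le8}\theta^{|a|}\big(Z^a(\nu\mathcal Q),e^{\Psi_a}Z^ag\big)\le-c\nu\mathcal D+C\nu\Xi^2. \tag{5.14}
$$

**Step 3: the collision term tested against the fluid part.** Let $|a|=8$ and $\beta=0$. Then $Z^a(\nu\mathcal Q)$ is orthogonal to $\ker L$. By (5.4),
$$
\big(Z^a(\nu\mathcal Q),e^{\Psi_{\rm top}}m'(U)Z^aU\big)=\big(Z^a(\nu\mathcal Q),e^{\Psi_{\rm top}}\psi\big),\qquad \psi=\big(1-e^{\Psi_U-\Psi_{\rm top}}\big)m'(U)Z^aU .
$$
Lemma 5.1(b) gives $\|\psi\|_{\Psi_{\rm top},*}\lesssim r\ell E^{1/2}$. By (4.3) and (5.13), for any $\epsilon>0$ this term is at most
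$$
C\nu(\mathcal D^{1/2}+\Xi)\,r\ell E^{1/2}\le\epsilon\nu\mathcal D+\nu\Xi^2+C_\epsilon(\nu\ell^2)\,r^2E .
$$
Now use $\nu\ell^2\lesssim1$ from (2.3). Combining with (5.14), for $\epsilon$ and $\varepsilon$ small,
$$
\sum_{|a|\le8}\theta^{|a|}\big(Z^a(\nu\mathcal Q),e^{\Psi_a}f_a\big)\le-c\nu\mathcal D+C\nu\mathcal N\sum_{|b|\le3}d_b^2+Cr^2E. \tag{5.15}
$$

**Step 4: integration in $x$.** The norm $\|\cdot\|_{\Psi_{\rm lo},*}$ does not depend on $x$. So (5.1) and (H′) give
$$
\operatorname{av}_z\Big(\nu\mathcal N\sum_{|b|\le3}d_b^2\Big)\lesssim\varepsilon^2\nu(z)\sup_{\mathbb B_z}\sum_{|b|\le3}d_b^2\lesssim\varepsilon^2\operatorname{av}_z(\nu\mathcal D).
$$
By (5.2), after integration against $\varphi$ the second term on the right of (5.15) is absorbed by the first, if $\varepsilon$ is small.

Multiply (5.12) by $\theta^{|a|}\varphi$, sum over $a$, and integrate in $x$. By (5.11) and $|\nabla\varphi|\le12r\varphi$, the flux term and the first term on the right contribute at most
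$$
\sum_{|a|\le8}\theta^{|a|}\iint\varphi\,\big(D\Psi_a+\Lambda r\langle v\rangle\big)e^{\Psi_a}f_a^2\,dv\,dx+C\int r\varphi E\,dx,
$$
for a fixed $\Lambda$. Lemma 5.1(c) bounds this by $C\int r^2\varphi E$. Finally, (5.3) gives $\partial_\tau|Z^aU|^2\lesssim rE$ for $|a|\le7$. This proves (5.10). ∎

## 6. Proof of stability

Let $\ell_0\le q$ be a small constant, chosen below, with $\tau_1:=\pi/2-\ell_0>\tau_0$. We write $C_*$ for constants that may depend on $\ell_0$.

Assume (H) on $[\tau_0,T]$, where $T<\pi/2$. By (3.3),
$$
\|h-1\|_{C^{10}}\le C_*\delta\qquad\text{for }\tau\le\min(T,\tau_1). \tag{6.1}
$$

**Step 1: improving (H′).** Suppose that (H′) holds on $[\tau_1,T']$, where $T'\le T$. Let
$$
\mathcal E=\sup_{\tau_1\le\tau\le T'}\ \sup_z\ \operatorname{av}_zE .
$$
This is finite because $h$ is regular. By (5.9), (6.1) and (3.4),
$$
E(\tau,x)\le C_*\delta^2\qquad\text{if }\tau=\tau_1\text{ or }r^2\ell\ge K. \tag{6.2}
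$$

Fix $z$ and put $R=\langle z\rangle$. Define
$$
\varphi=R^3\langle R(x-z)\rangle^{-6},\qquad \tilde\varphi=R^3\langle R(x-z)\rangle^{-4},\qquad E_z=\int\varphi E\,dx .
$$
Both weights have integrals independent of $z$. Since $R\le r+|x-z|\le2r\langle R(x-z)\rangle$, the logarithmic gradients of both are at most $12r$. So (5.2) gives $\int\tilde\varphi E\lesssim\mathcal E$.

We also have $r^2\le2R^2+2|x-z|^2$ and $R^2|x-z|^2\varphi\le\tilde\varphi$. Proposition 5.2 therefore gives
$$
E_z'\le CR^2E_z+C\mathcal E. \tag{6.3}
$$

Let $\tau_z$ be the time at which $\ell=\min(\ell_0,4K/R^2)$. For $\tau_1\le\tau\le\min(\tau_z,T')$, estimate (6.2) applies wherever $r\ge R/2$, and in particular on $\mathbb B_z$.

If $\tau_z<T'$, we claim that
$$
E_z(\tau_z)\le C_*\delta^2+C\ell_0\mathcal E .
$$
This follows directly from (6.2) when $\tau_z=\tau_1$. Otherwise $R^{-2}\le\ell_0$. On the remaining set $\{r<R/2\}$ we have $|x-z|\ge R/2$, so $\varphi\le4R^{-4}\tilde\varphi\le4\ell_0\tilde\varphi$. This proves the claim.

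Now integrate (6.3) from $\tau_z$. The interval has length at most $\min(\ell_0,4K/R^2)$, so the Gronwall factor is at most $e^{4CK}$. Since $\operatorname{av}_zE\lesssim E_z$, taking the supremum over $z$ and $\tau$ gives
$$
\mathcal E\le C_*\delta^2+C\ell_0\mathcal E,
$$
with $C$ independent of $\ell_0$. Fix $\ell_0$ so that $C\ell_0\le1/2$. From now on constants may depend on $\ell_0$, and we have
$$
\mathcal E\lesssim\delta^2. \tag{6.4}
$$

**Step 2: removing (H′).** Suppose $T>\tau_1$, and let $\delta$ be small. By (3.4), for all $z$ outside a ball depending on $T$, we have $\operatorname{av}_z\mathcal N\le\varepsilon^2/4$ throughout $[\tau_1,T]$. Since $\operatorname{av}_z\mathcal N$ is continuous in $(\tau,z)$, the function
$$
\max\big\{\varepsilon^2/4,\ \sup_z\operatorname{av}_z\mathcal N\big\}
$$
is continuous on $[\tau_1,T]$. It equals $\varepsilon^2/4$ at $\tau_1$, by (6.1). By (6.4) and (5.9), it keeps this value as long as (H′) holds. Hence (H′) and (6.4) hold on all of $[\tau_1,T]$.

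By (5.1) and (6.1), we conclude that
$$
\sum_{|a|\le5}\int e^{q\langle v\rangle^2}|Z^af|^2\,dv\lesssim\delta^2\qquad\text{on }[\tau_0,T]\times\mathbb R^3. \tag{6.5}
$$

**Step 3: removing (H).** Sobolev embedding in $v$ gives $|Z^af|\lesssim\delta$ for $|a|\le3$. So
$$
M^{3/4}(h-1)=\rho^{3/4}\mu^{1/4}f
$$
has $C^2$ norm $O(\delta)$. This improves (H) when $\delta_0$ is small. The norm in (H) is continuous in time, because $h$ is regular and $M$ decays. Thus (H) holds throughout the interval of existence.

By (3.3) and the continuation criterion, that interval is $[\tau_0,\pi/2)$. Finally,
$$
|G-M|=\rho\sqrt\mu\,|f|\lesssim\delta M^{1/2}.
$$
This proves part 1 of the Theorem. ∎

## 7. Proof of the asymptotics

By (5.3) and (6.5), $|\partial_\tau U|+|\nabla_xU|\lesssim\delta r$. So $U$ has a locally Lipschitz limit $U_\infty(x)$, with
$$
|U-U_\infty|\lesssim\delta r\ell,\qquad |U_\infty|\lesssim\delta,\qquad |\nabla U_\infty|\lesssim\delta r. \tag{7.1}
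$$
Put $G_\infty(x,v)=\rho(x)M_{U_\infty(x)}(v)$.

Fix $x$. By (2.4) and (6.5), $\|\partial_\tau g-\nu\mathcal Q\|\lesssim\delta r$. By (5.5), Lemma 4.1 with $\Psi=0$, and (6.5), for small $\delta$ we have
$$
(\mathcal Q,g)\le-c\|g\|_{0,*}^2 .
$$
Let $Y=\|g\|$ and $\lambda\ge1$. Splitting at $\langle v\rangle=\lambda$ and using (6.5) gives
$$
\|g\|_{0,*}^2\ge\lambda^{\gamma+2}(Y^2-Y_\lambda^2),\qquad Y_\lambda:=C\delta e^{-q\lambda^2/2}.
$$
Whenever $Y>Y_\lambda$, it follows that
$$
\partial_\tau Y\le-c\nu\lambda^{\gamma+2}(Y-Y_\lambda)+C\delta r. \tag{7.2}
$$

Let $t=\tan\tau$ be large and write $\Theta=\Theta(t)$. Define $t'=\tan\tau'$ by $\Theta(t')=\Theta/2$. Then
$$
\int_{\tau'}^\tau\nu=\rho\int_{t'}^t\langle s\rangle^{-3-\gamma}ds\simeq\rho\Theta,\qquad \frac\pi2-\tau'\le\frac1{t'}\le\frac2\Theta .
$$
Integrate (7.2) over $[\tau',\tau]$ with $\lambda=(1+\rho\Theta)^{1/|\gamma|}$. Using also (7.1), we obtain the local estimate
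$$
\|f-m(U_\infty)\|\lesssim\delta\exp\big(-c(\rho\Theta)^{2/|\gamma|}\big)+\delta r/\Theta. \tag{7.3}
$$

We have $\|G-G_\infty\|_{L^1}\le\int\rho\,\|f-m(U_\infty)\|\,dx$. Substituting $s=\frac12x\cdot Sx-\log\Theta$ gives
$$
\int\rho\,e^{-c(\rho\Theta)^{2/|\gamma|}}dx=\frac C\Theta\int_{-\log\Theta}^\infty e^{-s}\exp\big(-c'e^{-2s/|\gamma|}\big)(s+\log\Theta)^{1/2}ds\lesssim\frac{\sqrt{\log\Theta}}\Theta .
$$
Hence
$$
\|G(\tau)-G_\infty\|_{L^1}\lesssim\delta\,\frac{\sqrt{\log\Theta}}\Theta. \tag{7.4}
$$
Since $M$ is invariant under $\Phi$, (7.1) also gives
$$
\|G_\infty\circ\Phi_{-\ell}-G_\infty\|_{L^1}\lesssim\delta\ell\le\delta/\Theta. \tag{7.5}
$$

In the original variables, define
$$
F_\infty(x,v)=G_\infty\big(Ov,-O(x+Bv)\big).
$$
For each $v$ this is an isotropic Gaussian in $x$. Now (2.1), (7.4) and (7.5) give (1.3). This proves part 2. ∎

## 8. Proof of sharpness

In the rescaled variables, let
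$$
\zeta(v)=\sin v_1\sin v_2,\qquad \chi(x,v)=\tanh x_1+\zeta(v),\qquad h_0=1+\delta'\,\chi\circ\Phi_{\pi/2-\tau_0},
$$
with $\delta'>0$ small. Then $\delta\simeq\delta'$. By parity, $\sqrt\mu\,\zeta$ is orthogonal to $\ker L$.

For large $|x|$, let $\tau^x$ be the time at which $\ell=|x|^{-3/2}$. We claim that
$$
\big\|f(\tau^x,x,\cdot)-\delta'\sqrt\mu\,\chi(x,\cdot)\big\|\to0\qquad(|x|\to\infty). \tag{8.1}
$$

Fix $v$ and apply (3.5) at time $\tau^x$. Its first term tends to zero. For the second term, take any sequence with $|x|\to\infty$, and pass to a subsequence along which $(x,v)/|(x,v)|$ converges to a unit vector $w$. The position component of $\Phi_sw$ is analytic in $s$ and not identically zero, so it has finitely many zeros in $[-\pi,0]$. The integral in (3.5) therefore tends to zero by dominated convergence.

Also $\Phi_\ell(x,v)-(x,v)\to0$, because $\ell|x|\to0$. So $h(\tau^x,x,v)-1-\delta'\chi(x,v)\to0$ for each $v$. The bound (3.4) and dominated convergence give (8.1).

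**The limit is not a traveling Maxwellian.** By (8.1) and (7.1),
$$
\frac1{\rho(x)}\int G_\infty\,dv=1+\delta'\tanh x_1+o(1)\qquad(|x|\to\infty).
$$
Suppose that $\|F(t)-\mathcal M'(t)\|_{L^1}\to0$ for a traveling Maxwellian $\mathcal M'$. Then $F_\infty=\mathcal M'(0)$, so $G_\infty$ is a Gaussian on $\mathbb R^6$. The logarithm of the left side is then a polynomial in $x$. But it is bounded and nonconstant, which is a contradiction.

**The rate is attained.** By (2.4), (4.3) and (6.5),
$$
|\partial_\tau(f,\sqrt\mu\,\zeta)|\lesssim\delta(r+\nu).
$$
For a small constant $c_0>0$, consider the shell
$$
\Omega_t=\{x:\ c_0/2\le\rho(x)\Theta(t)\le c_0\}.
$$
For large $t$ and $x\in\Omega_t$, we have $|x|^2\simeq\log\Theta$. Hence $\tau^x<\tau$, and
$$
\int_{\tau^x}^\tau(r+\nu)\le o(1)+Cc_0 .
$$
Since $m'(0)$ takes values in $\ker L$, we also have $(m(U_\infty),\sqrt\mu\,\zeta)=O(\delta^2)$. With (8.1), this gives, uniformly on $\Omega_t$,
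$$
\frac1\rho\int(G-G_\infty)\,\zeta\,dv=\delta'\int\zeta^2\mu\,dv+O(c_0\delta+\delta^2)+o(1).
$$
For small $c_0$ and $\delta$, and large $t$, the right side is at least $c\delta$. Since $|\zeta|\le1$,
$$
\|G(\tau)-G_\infty\|_{L^1}\ge c\delta\int_{\Omega_t}\rho\,dx\gtrsim\delta\,\frac{\sqrt{\log\Theta}}\Theta .
$$
The error (7.5) is of lower order, so (2.1) gives the reverse of (1.3). This proves part 3. ∎
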